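\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
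\newcommand{\fz}{\mathfrak z}
\newcommand{\calO}{\mathcal O}
\newcommand{\calU}{\mathcal U}
\newcommand{\calS}{\mathcal S}
\newcommand{\calV}{\mathcal V}
\newcommand{\calN}{\mathcal N}

\title[A micro-local criterion for Archimedean periods]
{A micro-local criterion for the existence of periods of real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a reductive subgroup of a real reductive group $G$. We prove that an irreducible representation of $G$, unitary or not, has a non-zero $H$-invariant functional as soon as its central character allows it and its wave front set contains a stable point orthogonal to the Lie algebra of $H$. No sphericity is assumed. This is a converse, on the stable locus, to the micro-local necessary condition of Gourevitch--Sayag--Karshon. The theorem extends to parabolically induced representations and detects infinite multiplicities. As an application we determine, in every corank, the pairs of annihilator varieties that force a non-zero branching multiplicity from $\GL_{n+k}$ to $\GL_n$. We also treat trilinear forms on $\GL_n$, and arbitrary reductive subgroups of complex groups.
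\end{abstract}

\maketitle

\section{Problem and Set up}

Let $G$ and $H\subset G$ be the groups of real points of connected reductive algebraic groups $\mathbf G\supset\mathbf H$ over $\R$. Complex groups are included, by restriction of scalars. The first question of a branching problem is whether
\[
    \Hom_H(\pi,\sigma)\neq0
\]
for given irreducible representations $\pi$ of $G$ and $\sigma$ of $H$. For $\GL_{n+1}\supset\GL_n$ the answer is yes when both are generic \cite{JPSS,J}. For representations of Arthur type, Gan, Gross and Prasad conjectured that it is governed by the relevance of A-parameters \cite{GGP}. Their conjecture for Archimedean general linear groups is now a theorem of C.~Chen--R.~Chen \cite{CC} and Boisseau \cite{B}. See \cite{CCW} for recent progress on classical groups.

The proof in \cite{CC} rests on a general theorem of Gourevitch--Sayag--Karshon \cite[Thm.~A]{GSK}: if $H$ is spherical and $\pi$ has a non-zero $H$-invariant functional, then the nilpotent orbit attached to the annihilator of $\pi$ meets $\fh^\perp$. Conditions on the same intersection also give finiteness of multiplicities \cite{AG}. These results bound multiplicities from above. It is natural to ask for a statement in the other direction: \emph{when does the position of the nilpotent orbit of $\pi$ force a period to exist?} To our knowledge, no such criterion was available for a general pair $(G,H)$ and a general irreducible representation. The purpose of this paper is to prove one.

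Throughout, a representation is a Casselman--Wallach representation, and all linear maps are continuous. Let $Z$ be the intersection of $H$ with the center of $G$.

\begin{Def}
A point $\xi\in\fg^*$ is \emph{stable} if its $\mathbf H(\C)$-orbit is closed in $\fg^*_\C$ and its stabilizer in $H$ is $Z$.
\end{Def}

Let $P=MN$ be a parabolic subgroup of $G$, possibly $G$ itself, and let $\tau$ be an irreducible representation of $M$, with wave front set $\WF(\tau)\subset\fm^*$. Let $\fa_M^*\subset\fm^*$ be the real span of the differentials of the algebraic characters of $M$ defined over $\R$. For $\nu\in\fa_M^*$, put
\[
    \Sigma_\nu(\tau)=G\cdot\left\{\eta\in\fg^*~\big|~\eta|_\fn=0,\ \eta|_\fm\in\nu+\WF(\tau)\right\}.
\]
When $P=G$ this is simply $\nu+\WF(\tau)$. Here is our main result.

\begin{Thm}\label{T:Main}
Let $\pi=\Ind_P^G\tau$, and assume that $Z$ acts trivially on $\pi$. Suppose that, for some $\nu\in\fa_M^*$, the set $\Sigma_\nu(\tau)\cap\fh^\perp$ contains a stable point $\xi$.
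\begin{enumerate}
    \item The space $\Hom_H(\pi,\C)$ is non-zero.
    \item If $\xi$ lies in the closure of a coadjoint orbit $\calO\subset\Sigma_\nu(\tau)$ with $\dim\calO>2\dim H/Z$, then this space is infinite dimensional.
\end{enumerate}
\end{Thm}

The hypothesis sees $\tau$ only through its wave front set and its central character. No unitarity or temperedness is needed, and no parameter is excluded. For branching problems we obtain the following.

\begin{Cor}\label{C:Branching}
Let $\pi$ and $\sigma$ be irreducible representations of $G$ and $H$ on which $Z$ acts by the same character, and let $\xi\in\WF(\pi)$ be stable.
\begin{enumerate}
    \item If $\xi|_\fh\in\WF(\sigma)+\fa_H^*$, then $\Hom_H(\pi,\sigma)\neq0$.
    \item If $\xi\neq0$ and $\xi|_\fh\in\WF(\sigma)$, then $\Hom_H(\pi,\sigma)$ is infinite dimensional.
\end{enumerate}
In particular, if $\WF(\pi)\cap\fh^\perp$ contains a non-zero stable point, then every irreducible $\sigma$ with the right character of $Z$ is a quotient of $\pi$, with infinite multiplicity.
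\end{Cor}

For general linear groups the criterion is optimal among criteria that depend only on nilpotent orbits. Let $F=\R$ or $\C$, and $G_n=\GL_n(F)$. For an irreducible representation $\pi$ of $G_n$, let $AP(\pi)$ be the Jordan type of the dense orbit in its annihilator variety, and let $\dep(\pi)$ be the number of parts of $AP(\pi)$. Thus $\dep(\pi)=1$ means that $\pi$ is generic. If $\pi$ is unitary, then $\dep(\pi)$ is the largest entry of its $\mathrm{SL}_2$-type \cite[Thm.~B]{GS}.

\begin{Thm}\label{T:GL}
Let $n,k\geq1$, and let $\lambda$ and $\mu$ be partitions of $n+k$ and $n$. The following are equivalent.
\begin{enumerate}
    \item $\Hom_{G_n}(\pi,\sigma)\neq0$ for all irreducible representations $\pi$ of $G_{n+k}$ and $\sigma$ of $G_n$ with $AP(\pi)=\lambda$ and $AP(\sigma)=\mu$.
    \item Both $\lambda$ and $\mu$ have at most $k$ parts.
\end{enumerate}
When they hold, all these Hom spaces are infinite dimensional, except possibly when $\lambda$ and $\mu$ both consist of $k$ equal parts.
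\end{Thm}

For $k=1$, the implication (2)$\Rightarrow$(1) is the theorem on generic representations quoted above. Our proof does not use Whittaker models.

\begin{Thm}\label{T:Trilinear}
Let $n\geq2$, and let $\pi_1,\pi_2,\pi_3$ be irreducible representations of $G_n$ whose central characters have trivial product. Suppose that there are complex nilpotent matrices $A_i$ of Jordan type $AP(\pi_i)$, with sum zero and with no common invariant subspace other than $0$ and $\C^n$. Then
\[
    \dim\Hom_{G_n}(\pi_1\otimes\pi_2\otimes\pi_3,\C)=\infty.
\]
Such matrices exist if $\dep(\pi_1)+\dep(\pi_2)+\dep(\pi_3)<n$. They also exist if all $\pi_i$ are generic and $n\geq3$.
\end{Thm}

In the last application $H$ is arbitrary. By a principal series we mean a representation, possibly reducible, induced from a character of a Borel subgroup. Every generic irreducible representation of a complex group is a principal series \cite{V78}.

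\begin{Thm}\label{T:Complex}
Let $G\supset H$ be connected complex reductive groups, and $B_H$ a Borel subgroup of $H$. Let $\sigma$ be a principal series of $H$, and $\pi$ a representation of $G$ on which $Z$ acts by the same character as on $\sigma$.
\begin{enumerate}
    \item Suppose that $\pi$ is irreducible, with $\WF(\pi)=\overline\calO$, and that the stabilizer in $H$ of a general point of $\calO$ is $Z$. Then $\Hom_H(\pi,\sigma)\neq0$. This space is infinite dimensional if $\dim\calO>2\dim B_H/Z$.
    \item Suppose that $\fg$ is simple, $H\neq G$, and $\pi$ is a principal series. Then $\Hom_H(\pi,\sigma)\neq0$. This space is infinite dimensional unless $(\fg,\fh)$ is isomorphic to $(\mathfrak{sl}_{n+1},\mathfrak{gl}_n)$ or $(\mathfrak{so}_{n+1},\mathfrak{so}_n)$.
\end{enumerate}
\end{Thm}

So, for a complex simple group, the Gan--Gross--Prasad pairs are the only ones for which some generic $\sigma$ with the right character of $Z$ can have finite multiplicity in some generic $\pi$. It was known from Kobayashi--Oshima \cite{KO} that the other pairs have \emph{some} infinite multiplicity. Deitmar \cite{D} proved that trilinear forms on unitary principal series of $\mathrm{SL}_3(\R)$ form an infinite dimensional space. Symmetry breaking operators between principal series of strongly spherical pairs were constructed by Frahm \cite{Fr}.

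We should stress that stability is sufficient, but not necessary. In corank one it holds only for generic pairs of general linear groups, so the non-generic relevant pairs of \cite{CC,B} are outside the scope of Theorem \ref{T:Main}.

The proof has two steps. The first is algebraic. We find an $H$-invariant element $D$ of the enveloping algebra, with symbol non-zero at $\xi$, such that
\[
    \int_{H/Z}\langle\pi(h)\pi(D)v,w\rangle\,dh
\]
converges absolutely for all smooth vectors $v$ and $w$, however far $\pi$ is from being tempered. Making a period converge by an operator that commutes with the group is the idea of the regularization of Kudla--Rallis \cite{KR}, and the mechanism of decay is the one used by Casselman for matrix coefficients. The second step shows that these integrals do not vanish, by testing the associated relative character at $T\xi$ as $T\to\infty$. Here the closest earlier work is that of Nelson--Venkatesh \cite{NV}, who found the asymptotics of relative characters at stable points for tempered representations of Gan--Gross--Prasad pairs. We take from them the role of stability and the shape of the test functions. As we have no unitary structure, we work with the character alone. For the relation between wave front sets and unitary restriction, see \cite{HHO}.

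The paper is organized as follows. Section \ref{S:Prep} collects facts on characters and stable points. The operator $D$ is constructed in Section \ref{S:Conv}. In Section \ref{S:Models} we exhibit stable points and deduce all the other results from Theorem \ref{T:Main}, which is proved in Section \ref{S:Proof}.

\subsection*{Notations}
Put $r=\dim H/Z$ and $n_G=\dim G$, and fix a complement $\fh'$ of $\fz=\operatorname{Lie}Z$ in $\fh$. We write $\calU$ and $\calS$ for the enveloping and symmetric algebras of $\fg_\C$. The principal symbol $\sigma_u$ of $u\in\calU$ is viewed as a polynomial on $\fg^*$, with $\sigma_Y(\eta)=i\langle\eta,Y\rangle$ for $Y\in\fg$. Fix a Cartan involution of $G$ preserving $H$, with maximal compact subgroup $K$, and the associated Euclidean norms. For $h\in H/Z$, put
\[
    \|h\|=\|\Ad h\|=\|\Ad h^{-1}\|,\qquad \rho(h)=\min\left(1,\|\Ad h-1\|\right).
\]
The coadjoint action is written $g\eta$. The Fourier transform is $\widehat\varphi(\eta)=\int\varphi(X)e^{i\langle\eta,X\rangle}dX$, and $d\eta$ is the dual measure. Elements of $\calU$ and point masses $\delta_g$ act on $C_c^\infty(G)$ by convolution. Induction is normalized and tensor products are completed.

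\section{Preparations for the proof}\label{S:Prep}

Except in Section \ref{S:Models}, we keep the hypotheses of Theorem \ref{T:Main}. For $z\in\C$ let
\[
    \pi_z=\Ind_P^G\left(\tau\otimes e^{z\nu}\right),
\]
with character $\Theta_z$. Every element of $\Sigma_\nu(\tau)$ agrees with $\nu$ on $\fz$, and $\xi$ vanishes on $\fz$. Hence $\nu|_\fz=0$, and $Z$ acts trivially on all $\pi_z$.

We realize the $\pi_z$ on one space $V$ of functions on $K$, and their contragredients on one space $V^\vee$. Then $\pi_z(g)v$ is holomorphic in $z$, and $\pi_z(u)$ is polynomial in $z$ for $u\in\calU$. Take a Hilbert completion of $V$ on which $K$ acts unitarily. There are constants $A$ and $m$ such that, uniformly for $|\operatorname{Re}z|\leq1$,
\begin{equation}\label{E:Growth}
    \|\pi_z(h)\|\ll\|h\|^A,\qquad |\Theta_z(\delta_h*f)|\ll\|h\|^A\|f\|_{C^m}
\end{equation}
for $h\in H$ and $f$ supported in a fixed compact set. The first bound is moderate growth. The second follows from it, since the multiplicities of $K$-types grow polynomially. We enlarge $A$ so that $\|h\|^{-A}$ is integrable on $H/Z$.

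\subsection{Scaling limits of characters}

Fix a small ball $\calV\subset\fg$ around $0$. For $T$ large and $\varphi\in C_c^\infty(T\calV)$, define a function $\varphi_T$ on $G$, supported in $\exp\calV$, by
\[
    \varphi_T(\exp X)=T^{n_G}\varphi(TX).
\]
We use the same notation for $M$. By Barbasch--Vogan \cite{BV}, there are an integer $d_\tau\geq0$ and a non-zero linear combination $\mu_\tau$ of invariant measures on nilpotent orbits in $\fm^*$ such that
\begin{equation}\label{E:BV}
    \lim_{T\to\infty}T^{-d_\tau}\Theta_\tau(\varphi_T)=\int\widehat\varphi\,d\mu_\tau,\qquad\varphi\in C_c^\infty(\fm).
\end{equation}
The measure $\mu_\tau$ is positive \cite{SV}. Its support is $\WF(\tau)$, and the Zariski closure of $\WF(\tau)$ is the annihilator variety \cite{R}. (These results extend from connected semisimple groups to $M$ by restriction to the identity component of the derived group.) It follows from (\ref{E:BV}) that $\WF(\tau^\vee)=-\WF(\tau)$, and that the wave front set of an outer tensor product is the product of the wave front sets.

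\begin{Lem}\label{L:Scaling}
Put $d=d_\tau+\dim\fn$ and $\theta_T(\varphi)=T^{-d}\Theta_{iT}(\varphi_T)$.
\begin{enumerate}
    \item For $\varphi\in C_c^\infty(T\calV)$, the number $|\theta_T(\varphi)|$ is bounded by a Schwartz seminorm of $\varphi$ that does not depend on $T$.
    \item There is a $G$-invariant positive measure $\mu$ with support $\Sigma_\nu(\tau)$ such that $\theta_T(\varphi^{(T)})\to\int\widehat\varphi\,d\mu$ whenever $\varphi^{(T)}\in C_c^\infty(T\calV)$ tends to $\varphi$ in the Schwartz space.
\end{enumerate}
\end{Lem}

\begin{proof}
Assume first that $P=G$ and $\nu=0$. By (\ref{E:BV}) and the Banach--Steinhaus theorem, there is an $l$ such that $|\Theta_\tau(\psi_T)|\ll T^d\|\psi\|_{C^l}$ for $T$ large and $\psi$ supported in the ball of radius $2$. Decompose $\varphi=\sum_{j\geq0}\varphi_j$ dyadically, with $\varphi_j$ supported in $|X|\leq2^{j+1}$, and in $|X|\geq2^{j-1}$ if $j\geq1$. Since $\calV$ is small, $T/2^j$ is large whenever $\varphi_j\neq0$. Moreover $(\varphi_j)_T=\psi_{T/2^j}$ with $\psi(X)=2^{jn_G}\varphi_j(2^jX)$. Hence
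\[
    |\theta_T(\varphi)|\ll\sum_j2^{j(n_G+l)}\|\varphi_j\|_{C^l},
\]
which proves (1). Part (2) follows from (1), (\ref{E:BV}), and the density of $C_c^\infty$ in the Schwartz space.

In general we use the formula for an induced character,
\[
    \Theta_z(f)=\Theta_\tau\left(e^{z\nu}f^P\right),\qquad f^P(x)=\delta_P(x)^{1/2}\int_K\int_Nf(kxyk^{-1})\,dy\,dk.
\]
For $f=\varphi_T$ and $z=iT$ it gives $e^{z\nu}f^P=T^{\dim\fn}\psi_T$, where
\[
    \psi(X)=e^{i\langle\nu,X\rangle}\delta_P(e^{X/T})^{1/2}\int_K\int_\fn\varphi\left(\Ad(k)\,T\log(e^{X/T}e^{Y/T})\right)dY\,dk,\qquad X\in\fm.
\]
On the relevant domain, the map $(X,Y)\mapsto T\log(e^{X/T}e^{Y/T})$ has size comparable to $|X|+|Y|$, has bounded derivatives of every positive order, and tends to $X+Y$. So the maps $\varphi\mapsto\psi$ are equicontinuous for the Schwartz topologies and converge. The first case, applied to $M$, now gives (1) and (2), with
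\[
    \int a\,d\mu=\mathrm{const}\cdot\int_K\int_{\fm^*}\int_{\fp^\perp}a\left(k(\nu+\eta+\zeta)\right)d\zeta\,d\mu_\tau(\eta)\,dk.
\]
This measure has support $\Sigma_\nu(\tau)$. It is $G$-invariant because characters are invariant under conjugation.
\end{proof}

\subsection{Stable points and a semicontinuity lemma}

We use two facts from invariant theory \cite[Ch.~1 and Cor.~2.5]{MFK}. Invariant polynomials separate disjoint closed invariant subsets of $\fg^*_\C$. The points with closed orbit and finite stabilizer modulo the center form a Zariski open set, on which the action is proper and the fibers of the quotient map are orbits.

\begin{Lem}\label{L:Proper}
The point $\xi$ has a compact neighborhood $\Omega$, consisting of stable points, such that
\[
    |h\eta-\eta|\gg\rho(h)\qquad\text{for all }h\in H/Z\text{ and }\eta\in\Omega.
\]
\end{Lem}

\begin{proof}
No non-zero element of $\fh'$ fixes $\xi$. So the inequality holds for $h$ in a neighborhood $W$ of $1$ and $\eta$ near $\xi$. The action is proper near $\xi$ and the stabilizer of $\xi$ in $H/Z$ is trivial. Hence there is a ball $\Omega'$ around $\xi$ with $h\Omega'\cap\Omega'=\emptyset$ for all $h\notin W$. Take for $\Omega$ a smaller closed ball.
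\end{proof}

We write $\Omega^\circ$ for the interior of $\Omega$.

\begin{Lem}\label{L:Fiber}
\begin{enumerate}
    \item If $\xi\in\overline\calO$ for an orbit $\calO\subset\Sigma_\nu(\tau)$, then $\calO\cap\fh^\perp\cap\Omega^\circ$ is a non-empty submanifold of codimension $r$ in $\calO$.
    \item The formula
    \[
        \mu^0(b)=\int_{\fh'}\left(\int b(\eta)e^{i\langle\eta,Y\rangle}d\mu(\eta)\right)dY,\qquad b\in C_c^\infty(\Omega^\circ),
    \]
    defines a positive measure on $\Omega^\circ$, whose support contains $\Sigma_\nu(\tau)\cap\fh^\perp\cap\Omega^\circ$.
\end{enumerate}
\end{Lem}

\begin{proof}
The map $g\mapsto(g\eta)|_{\fh'}$ is a submersion at every $g$ for which $g\eta$ is stable, since the transpose of its differential is the infinitesimal action of $\fh'$ on $g\eta$. All elements of $\Sigma_\nu(\tau)$ vanish on $\fz$. So (1) follows from the implicit function theorem, applied with $\eta\in\calO$ close to $\xi$.

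For (2), take $\kappa\in C_c^\infty(G)$ with $\kappa\geq0$, $\kappa(1)>0$ and $\int\kappa=1$. As $\mu$ is invariant, the push-forward of $b\mu$ to $(\fh')^*$ is the integral, against $d\mu(\eta)$, of the push-forwards of $\kappa(g)b(g\eta)\,dg$ under these submersions. It therefore has a smooth, compactly supported density. By Fourier inversion, $\mu^0(b)$ is a positive multiple of the value of this density at $0$. This value is non-negative if $b\geq0$. If also $b(\xi')>0$ for some $\xi'\in\Sigma_\nu(\tau)\cap\fh^\perp$, then all $\eta$ near $\xi'$ contribute positively, and they form a set of positive $\mu$-measure.
\end{proof}

The next lemma is the familiar passage to a leading coefficient; compare \cite{GSS}.

\begin{Lem}\label{L:Semicont}
Let $\ell_{1,z},\dots,\ell_{q,z}\in\Hom_H(\pi_z,\C)$ be holomorphic families on the strip $|\operatorname{Re}z|<1$. If they are linearly independent at one point, then $\dim\Hom_H(\pi_0,\C)\geq q$.
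\end{Lem}

\begin{proof}
Choose $v_1,\dots,v_q\in V$ such that $\det(\ell_{i,z}(v_j))$ is not identically zero. Suppose that $\sum c_i\ell_{i,0}=0$ with, say, $c_1=1$. Replace $\ell_{1,z}$ by $z^{-1}\sum c_i\ell_{i,z}$. By Cauchy's formula this is again a holomorphic family of continuous functionals, and it is invariant at $z=0$ by continuity. The order of vanishing of the determinant at $0$ has dropped by one. So after finitely many steps the $\ell_{i,0}$ are independent.
\end{proof}

\section{Convergent period integrals}\label{S:Conv}

\subsection{The regularizing operator}

Let $\fa$ be the Lie algebra of a maximal split torus of $H$, stable under the Cartan involution, and let $\fa'$ be a rational complement of $\fa\cap\fz$ in $\fa$. Modulo $Z$, every $h\in H$ can be written as $k_1e^Xk_2$ with $k_1,k_2\in K\cap H$ and $X\in\fa'$, and then $\log\|h\|$ is comparable to $|X|$. Cover $\fa'$ by finitely many rational simplicial cones, on each of which no weight of $\fa$ in $\fg$ changes sign. Let $\Gamma$ be a finite set of non-trivial cocharacters in $\fa'$ containing generators of all these cones.

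For $\gamma\in\Gamma$, let $\fg_\C=\overline\fn_\gamma\oplus\fl_\gamma\oplus\fn_\gamma$ be the decomposition by the sign of the $\gamma$-weights. For $L\geq1$, let $U(\fn_\gamma)_{\geq L}$ be the sum of the $\gamma$-weight spaces of weight at least $L$, and put
\[
    I_{\gamma,L}=\calU\cdot U(\fn_\gamma)_{\geq L}=U(\overline\fn_\gamma)\,U(\fl_\gamma)\,U(\fn_\gamma)_{\geq L}.
\]

The points of $\fg_\C^*$ whose stabilizer is infinite modulo the center form a closed invariant cone, disjoint from the closed orbit of $\xi$. Hence there is a homogeneous $p\in\calS^H$ that vanishes on this cone and has $p(\xi)\neq0$. In particular $p$ vanishes on the fixed space $\fl_\gamma^*$ of each $\gamma\in\Gamma$. We shrink $\Omega$ so that $p$ has no zero on it.

\begin{Prop}\label{P:Operator}
For every $L\geq1$ there is an element $D\in\calU^H\cap\bigcap_{\gamma\in\Gamma}I_{\gamma,L}$ whose principal symbol is a power of $p$.
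\end{Prop}

\begin{proof}
Put $R=\calU^H$, so that $\gr R=\calS^H$. Let $H_\gamma$ be the centralizer of $\gamma$ in $\mathbf H(\C)$, and consider the filtered left $R$-module
\[
    \calN_\gamma=(\calU/I_{\gamma,L})^{H_\gamma}.
\]
We claim that $\gr\calN_\gamma$ is finitely generated over $\calS^H$ and is killed by $p^L$.

Since $H_\gamma$ is reductive and contains $\gamma$, we have
\[
    \gr\calN_\gamma=\bigoplus_{0\leq j<L}\left(S(\overline\fn_\gamma)_{-j}\otimes S(\fl_\gamma)\otimes S(\fn_\gamma)_j\right)^{H_\gamma},
\]
where the subscripts are $\gamma$-weights. An element of $\calS^H$ has $\gamma$-weight zero. So it preserves the decreasing filtration by $j$, and it acts on the graded pieces through its restriction to $\fl_\gamma^*$. Thus $p$ kills each of the $L$ pieces. Each piece is a module of covariants, hence is finitely generated over $S(\fl_\gamma)^{H_\gamma}$.

Now we use Luna's theorem \cite{Lu75}: if a reductive group acts on an affine variety $X$, and $S$ is a reductive subgroup with normalizer $N(S)$, then the map from $X^S/\!\!/N(S)$ to the quotient of $X$ is finite. The group $H_\gamma$ has finite index in the normalizer of the image of $\gamma$. So $S(\fl_\gamma)^{H_\gamma}$ is finite over $\calS^H$, and the claim follows.

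Let $\calN=\bigoplus_\gamma\calN_\gamma$ and $x=(1,\dots,1)\in\calN$. By the claim, the filtration $F_\bullet\calN$ is good. As $\calS^H$ is noetherian, it induces a good filtration on $Rx$. Any two good filtrations are equivalent, so there is an integer $c$ with
\[
    F_j\calN\cap Rx\subset(F_{j+c}R)\,x\qquad\text{for all }j.
\]
Choose $E\in R$ with symbol $p^L$, of degree $l$ say. By the claim, $E\cdot F_j\calN\subset F_{j+l-1}\calN$. Hence $E^sx\in(F_{sl-s+c}R)\,x$ for every $s$. For $s>c$ this gives $E^sx=E'x$ with $E'\in R$ of degree less than $sl$. The element $D=E^s-E'$ kills $x$ and has symbol $p^{Ls}$.
\end{proof}

\subsection{Decay along the subgroup}

\begin{Prop}\label{P:Decay}
There is a constant $c>0$, independent of $L$, with the following properties. Let $D$ be as in Proposition \ref{P:Operator}, and let $e$ be its degree.
\begin{enumerate}
    \item For $z$ in a compact subset of the strip $|\operatorname{Re}z|<1$, there are continuous seminorms on $V$ and $V^\vee$ such that
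    \[
        |\langle\pi_z(h)\pi_z(D)v,w\rangle|\leq\|h\|^{A-cL}\,\|v\|\,\|w\|.
    \]
    \item For $t\in\R$ and $f$ supported in a fixed compact set,
    \[
        |\Theta_{it}(\delta_h*D*f)|\ll\|h\|^{A-cL}\,\|f\|_{C^{m+e}},
    \]
    uniformly in $t$ and $h$.
\end{enumerate}
\end{Prop}

\begin{proof}
Write $h=k_1ak_2$ with $a=e^X$. The vector $X$ lies in one of our cones, so $X=\sum t_\gamma\gamma$ with $t_\gamma\geq0$, the sum being over the generators of that cone. Fix the generator $\gamma$ with the largest coefficient, so that $t_\gamma\geq c\log\|h\|$.

Expand $D$ in a Poincar\'e--Birkhoff--Witt basis of $\fa$-weight vectors adapted to $\gamma$. Since $D$ lies in $I_{\gamma,L}$ and has weight zero, we get
\[
    D=\sum_jx_jy_j,\qquad\deg x_j+\deg y_j\leq e,
\]
where $y_j\in U(\fn_\gamma)$ is a monomial of weight $\beta_j$ with $\beta_j(\gamma)\geq L$, and $x_j$ has weight $-\beta_j$. The weights of $\fn_\gamma$ are positive on $\gamma$, hence non-negative on the whole cone. Therefore $\beta_j(X)\geq t_\gamma L\geq cL\log\|h\|$. As $D$ commutes with $k_2$,
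\[
    \delta_h*D=\sum_je^{-\beta_j(X)}\,\delta_{k_1}*x_j*\delta_a*y_j*\delta_{k_2}.
\]
Both statements now follow from (\ref{E:Growth}). For (1), move $\delta_{k_1}*x_j$ onto $w$. For (2), move it to the right of $f$ by the invariance of the trace.
\end{proof}

From now on we fix $L$ with
\begin{equation}\label{E:L}
    cL>2A+4(n_G+m+r),
\end{equation}
and a corresponding $D$, of degree $e$. Note that $e$ does not enter (\ref{E:L}). For $w\in V^\vee$ and $|\operatorname{Re}z|<1$, put
\[
    \ell_{z,w}(v)=\int_{H/Z}\langle\pi_z(h)\pi_z(D)v,w\rangle\,dh.
\]
By Proposition \ref{P:Decay}(1) the integral converges absolutely. Since $D$ commutes with $H$, it defines a holomorphic family of elements of $\Hom_H(\pi_z,\C)$.

Let $(v_j)$ be an orthonormal basis of $V$ adapted to the $K$-types, with dual basis $(v_j^*)$, and let $f\in C_c^\infty(G)$. In every continuous seminorm, $\pi_z(f)v_j$ decreases rapidly and $v_j^*$ grows polynomially in the $K$-type. So we may integrate the trace term by term. For $E\in\calU^H$ this gives
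\begin{equation}\label{E:RelChar}
    \int_{H/Z}\Theta_z(\delta_h*D*E*f)\,dh=\sum_j\ell_{z,v_j^*}\left(\pi_z(E)\pi_z(f)v_j\right).
\end{equation}

\section{Stable points and higher corank models}\label{S:Models}

In this section we assume Theorem \ref{T:Main} and derive the other results.

\subsection{From periods to branching}

\begin{Prop}\label{P:Branching}
Let $\pi=\Ind_P^G\tau$ and $\sigma=\Ind_Q^H\tau'$, with $\tau$ and $\tau'$ irreducible, and assume that $Z$ acts on $\pi$ and $\sigma$ by the same character. Let $\calO\subset\Sigma_\nu(\tau)$ and $\calO'\subset\Sigma_{\nu'}(\tau')$ be coadjoint orbits of $G$ and $H$. If there is a stable $\xi\in\overline\calO$ with $\xi|_\fh\in\overline{\calO'}$, then $\Hom_H(\pi,\sigma)\neq0$. If moreover $\dim\calO+\dim\calO'>2r$, then this space is infinite dimensional.
\end{Prop}

\begin{proof}
By the Casselman--Wallach theorem, $\Hom_H(\pi,\sigma)\simeq\Hom_H(\pi\otimes\sigma^\vee,\C)$. Apply Theorem \ref{T:Main} to the diagonal subgroup $H\subset G\times H$, whose intersection with the center is again $Z$. The point $(\xi,-\xi|_\fh)$ is orthogonal to the diagonal, lies in the closure of $\calO\times(-\calO')$, and is stable because $\xi$ is.
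\end{proof}

\begin{Lem}\label{L:Nilpotent}
If $\xi\in\fh^\perp$ is stable, nilpotent and non-zero, then $\dim G\xi>2r$.
\end{Lem}

\begin{proof}
Near $\xi$, the set $G\xi\cap\fh^\perp$ is a manifold of dimension $\dim G\xi-r$, by the submersion in Lemma \ref{L:Fiber}. It contains the $r$-dimensional orbit $H\xi$ and the ray $\R_{>0}\xi$. The orbit is closed and does not contain $0$, so some homogeneous invariant of positive degree is non-zero at $\xi$. This invariant is constant on $H\xi$ and has non-zero derivative along the ray. Hence $\dim G\xi-r>r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Branching}]
Part (1) is Proposition \ref{P:Branching} with $P=G$ and $Q=H$. For (2), apply also Lemma \ref{L:Nilpotent} to the point $(\xi,-\xi|_\fh)$. The last assertion holds because $0\in\WF(\sigma)$.
\end{proof}

\subsection{General linear groups in arbitrary corank}

We identify matrices with linear forms by the real part of the trace. Nilpotent orbits of $G_n$ are determined by their Jordan type. So $\WF(\pi)$ consists of all nilpotent matrices over $F$ whose type is dominated by $AP(\pi)$, and $\fa_{G_n}^*$ consists of the real scalar matrices. Write $F^{n+k}=W\oplus E$ with $G_n=\GL(W)$. For an endomorphism $X$ of $W\oplus E$, the restriction to $\fg_n$ is its corner $X_W\in\operatorname{End}(W)$. Here $Z$ is trivial.

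\begin{Lem}\label{L:Corner}
If $X$ and $X_W$ have no common eigenvalue, then $X$ is stable.
\end{Lem}

\begin{proof}
We may work over $\C$. On an $X$-invariant subspace of $W$, the maps $X$ and $X_W$ agree, so such a subspace is zero. On the quotient by an $X$-invariant subspace containing $E$, they induce the same map, so such a subspace is everything.

If $g\in\GL(W)$ commutes with $X$, then $\ker(g-1)$ is invariant and contains $E$, so $g=1$. Let $\gamma$ be a cocharacter of $\GL(W)$ such that $\gamma(t)X\gamma(t)^{-1}$ has a limit as $t\to0$. The sum of its positive weight spaces is $X$-invariant and lies in $W$. The sum of its non-negative weight spaces is $X$-invariant and contains $E$. Hence $\gamma$ is trivial, and the orbit of $X$ is closed by the Hilbert--Mumford criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:GL}]
Assume (2). Write $n=qk+s$ with $0\leq s<k$. Let $\mu^0=(m_1,\dots,m_k)$ have $s$ entries $q+1$ and $k-s$ entries $q$, and put $\lambda^0=(m_1+1,\dots,m_k+1)$. Every partition of $n$ with at most $k$ parts dominates $\mu^0$. So $\mu$ dominates $\mu^0$, and likewise $\lambda$ dominates $\lambda^0$.

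A Jordan block of size $m_i$ with eigenvalue $1$ has a cyclic vector. We can therefore add a row and a column to it so as to obtain any prescribed characteristic polynomial, and in particular a nilpotent matrix $X_i$ of size $m_i+1$. Put $X=\bigoplus_iX_i$. It is nilpotent of type at most $\lambda^0$, and $X_W-1$ is nilpotent of type $\mu^0$. Thus $X\in\WF(\pi)$ and $X_W\in1+\WF(\sigma)$, and $X$ is stable by Lemma \ref{L:Corner}. Proposition \ref{P:Branching} gives (1).

For the dimension, recall that the orbit $\calO_\lambda$ has dimension $|\lambda|^2-\sum_i(\lambda^t_i)^2$ over $F$. This gives
\[
    \dim_F\calO_\lambda+\dim_F\calO_\mu-2n^2\ \geq\ \dim_F\calO_{\lambda^0}+\dim_F\calO_{\mu^0}-2n^2=2s(k-s).
\]
The left side is positive unless $s=0$, $\lambda=\lambda^0$ and $\mu=\mu^0$. Proposition \ref{P:Branching} then gives the last assertion.

Now assume that (2) fails. We use the Capelli identity \cite{HU} in the following form. If $a+b<j$, there is a central element of $U(\mathfrak{gl}_j)$, with symbol the determinant, that acts by zero on the functions of $a$ vectors and $b$ covectors in $F^j$. The case $b>0$ follows from the case $b=0$ by the Fourier automorphism of the Weyl algebra. For $F=\C$ we use the holomorphic copy of $\mathfrak{gl}_j$. On the twist by $|\det|^z$ of a given irreducible representation, such an element acts by a polynomial of degree $j$ in $z$. So it kills only finitely many twists.

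For any partition $\lambda$, the representation $1_{\lambda^t_1}\times1_{\lambda^t_2}\times\cdots$ induced from trivial characters is irreducible, does not depend on the order of the factors, and has associated partition $\lambda$ \cite{V86,GS}. Twisting does not change associated partitions.

\smallskip
$\bullet$ \textit{Case 1}: $\lambda^t_1>k$. Let $\pi$ be this induced representation, with the block $\lambda^t_1$ placed last. Evaluation at the identity is equivariant, for a power of $|\det|$, under the subgroup fixing the first $a=n+k-\lambda_1^t$ basis vectors. So, after a twist, $\pi$ embeds in the smooth functions on an open subset of $(W\oplus E)^a$. As $a<n$, a Capelli element of $U(\mathfrak{gl}_n)$ kills $\pi$, and hence all its $G_n$-quotients. Almost every twist of a given $\sigma$ is therefore not a quotient of $\pi$.

\smallskip
$\bullet$ \textit{Case 2}: $\mu^t_1>k$. Let $\sigma$ be the induced representation attached to $\mu$, with the first block acting on a subspace $W_1\subset W$ of dimension $\mu_1^t$. Let $S\subset\GL(W)$ be the subgroup acting trivially on $W/W_1$. After twisting $\sigma$, we may assume that evaluation at the identity is $S$-invariant. Any irreducible $\pi$ with $\Hom_{G_n}(\pi,\sigma)\neq0$ then embeds in $C^\infty(G_{n+k}/S)$.

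Inside $G_{n+k}$, the group $S$ is the stabilizer of $k$ vectors spanning $E$ and of $n+k-\mu_1^t$ covectors spanning $W_1^\perp$. So $G_{n+k}/S$ is an orbit in a space of fewer than $n+k$ vectors and covectors. A Capelli element of $U(\mathfrak{gl}_{n+k})$ thus kills $\pi$. This excludes almost every twist of a given $\pi$.

\smallskip
In both cases (1) fails.
\end{proof}

\subsection{Trilinear forms}

\begin{proof}[Proof of Theorem \ref{T:Trilinear}]
Here $G=G_n^3$, the subgroup $H$ is the diagonal, and $Z$ is its center. An absolutely irreducible triple $(A_1,A_2,A_3)$ has a closed orbit and a scalar stabilizer, so it is stable. It lies in $\fh^\perp$ if its sum is zero. By Theorem \ref{T:Main} and Lemma \ref{L:Nilpotent}, it suffices to find such a triple over $F$ with the given Jordan types. For $F=\C$ this is the hypothesis.

For $F=\R$ we use the work of Crawley-Boevey. By \cite[Sect.~3]{CB03}, irreducible triples correspond to simple representations of the preprojective algebra of a star-shaped quiver, of a certain dimension vector $\alpha$. The correspondence is defined over $\R$. Let $\operatorname{Rep}$ be the space of representations of the quiver of dimension $\alpha$, and let $p(\alpha)$ be one minus the Tits form. If a simple representation exists, then the zero fiber $\mathcal Z\subset T^*\operatorname{Rep}$ of the moment map is irreducible, has dimension $\dim\operatorname{Rep}+p(\alpha)$, and its general point is simple \cite[Thm.~1.2]{CB01}.

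The fiber of $\mathcal Z$ over $x\in\operatorname{Rep}$ is a vector space of dimension $p(\alpha)+\dim\operatorname{End}(x)-1$. So a general $x$, which we may take real, has only scalar endomorphisms. Then $(x,0)$ is a smooth real point of $\mathcal Z$. Real points are therefore Zariski dense in $\mathcal Z$, and some of them are simple over $\C$.

Finally, by \cite[Sect.~5]{CB03}, an irreducible triple exists if and only if $\sum_i\rk A_i\geq2n$, apart from two explicit families in which equality holds. As $\rk A_i=n-\dep(\pi_i)$, this covers the case $\sum_i\dep(\pi_i)<n$, and so three generic representations for $n\geq4$. For three generic representations and $n=3$, the vector $\alpha$ is the minimal imaginary root of $\widetilde E_6$, which is in neither family.
\end{proof}

\subsection{Complex groups}

In this subsection dimensions are complex, and we identify complex and real linear forms by taking real parts. A point is then stable if and only if its $H$-orbit is closed and its stabilizer is $Z$. Let $T_H\subset B_H$ be a maximal torus. The space $\fa_{T_H}^*$ is a real form of $\mathfrak t_H^*$, so it is Zariski dense. For a character $\chi$ of $T_H$ and a regular $\eta\in\fa_{T_H}^*$, we have $\Sigma_\eta(\chi)=H\eta$.

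\begin{proof}[Proof of Theorem \ref{T:Complex}]
(1) Let $\calO^\circ\subset\calO$ be a dense open $H$-stable subset on which the stabilizer is $Z$. The restriction map $\calO^\circ\to(\fh/\fz)^*$ is a submersion, so its image contains a dense open $H$-stable subset. We can therefore choose $\xi\in\calO^\circ$ such that $\eta=\xi|_\fh$ is a regular element of $\fa_{T_H}^*$. Avoiding countably many hyperplanes, we may also assume that $\eta$ is non-zero on every cocharacter of $T_H$ with image not contained in $Z$.

We claim that $H\xi$ is closed. If not, its closure contains a point $\xi_0$ whose stabilizer is infinite modulo $Z$. Since $H\eta$ is closed, we may assume that $\xi_0|_\fh=\eta$. The stabilizer of $\xi_0$ then lies in $T_H$, so $\xi_0$ is fixed by a cocharacter $\gamma$ of $T_H$ with image not contained in $Z$. Now $\xi_0$ is a nilpotent element for the Levi subgroup centralizing $\gamma$, so it vanishes on the center of this Levi subgroup. Hence $\langle\eta,\gamma\rangle=0$, which is a contradiction.

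Thus $\xi$ is stable, and Proposition \ref{P:Branching} applies with $\calO'=H\eta$. The inequality $\dim\calO+\dim H\eta>2\dim H/Z$ is equivalent to $\dim\calO>2\dim B_H/Z$.

(2) Write $\fg=\fh\oplus\fq$, orthogonally for the Killing form. The subalgebra generated by $\fq$ is a non-zero ideal, so it is $\fg$. Hence an element $h\in H\smallsetminus Z$ of finite order acts non-trivially on $\fq$, and
\[
    \dim H\cdot\fg^h\leq\dim\fg^h+\dim\fh-\dim\fh^h<\dim\fg.
\]
There are countably many conjugacy classes of such $h$. The stabilizer of a regular semisimple element is diagonalizable, so its elements of finite order are Zariski dense in it. It follows that a very general point of $\fg\simeq\fg^*$ has stabilizer $Z$. General $H$-orbits are closed, because $\fg$ is an orthogonal representation of $H$ \cite{Lu72}. So the stable points form a dense open set.

The map $\fg^*\to\fg^*/\!\!/G\times\fh^*/\!\!/H$ is dominant. Indeed, its first component is dominant, and $G\xi\to\fh^*$ is a submersion at every stable $\xi$. Hence there is a stable $\xi$ such that $\xi$ and $\xi|_\fh$ are conjugate to regular elements of $\fa_{T_G}^*$ and $\fa_{T_H}^*$. Proposition \ref{P:Branching} shows that $\Hom_H(\pi,\sigma)$ is non-zero, and that it is infinite dimensional if
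\[
    c_0=\dim G/B_G-\dim B_H
\]
is positive.

It remains to identify $c_0$. The variety $(G\times H)/H$ has isotropy representation $\fg$, with finite generic stabilizer. By \cite{Kn}, its rank is $\rk G+\rk H$, and twice its complexity plus its rank equals $\dim\fg-\dim H$. So its complexity is $c_0$. Thus $c_0>0$ unless this variety is spherical. By Kr\"amer's classification \cite{Kr} (see also \cite[Thm.~D]{KO}), it is spherical only for the two families in the statement.
\end{proof}

\section{Proof of the main theorem}\label{S:Proof}

\subsection{Localization along the subgroup}

Fix a closed ball $\calV_0$ around $0$, of smaller radius than $\calV$. An \emph{amplitude} is a smooth function $b(X,\eta)$ supported in $\calV_0\times\Omega$. To it we attach the function on $G$, supported in $\exp\calV_0$, given by
\[
    f_{T,b}(\exp X)=T^{n_G}\int b(X,\eta)e^{-iT\langle\eta,X\rangle}d\eta,
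\]
and we put
\[
    I_T(h,b)=\Theta_{iT}(\delta_h*f_{T,b}).
\]
Clearly $\|f_{T,b}\|_{C^l}\ll T^{n_G+l}\|b\|_{C^l}$. Differentiating under the integral sign, we see that for $u\in\calU$ of degree $l$,
\begin{equation}\label{E:Symbol}
    u*f_{T,b}=T^lf_{T,b'},\qquad\lim_{T\to\infty}b'(0,\eta)=\sigma_u(\eta)\,b(0,\eta),
\end{equation}
where $b'$ is an amplitude depending polynomially on $1/T$.

Fix $\delta>0$ so small that every $h\in H/Z$ with $\rho(h)\leq\delta$ is of the form $e^Y$, with $Y\in\fh'$, $|Y|$ comparable to $\rho(h)$, and $e^Y\exp\calV_0\subset\exp\calV$. For such $Y$ we have $\delta_{e^Y}*f_{T,b}=\varphi_T$, where
\begin{equation}\label{E:Translate}
    \varphi(X)=\int b(X'/T,\eta)e^{-i\langle\eta,X'\rangle}d\eta,\qquad X'=T\log\left(e^{-Y}e^{X/T}\right).
\end{equation}
The map $X\mapsto X'$ has bounded derivatives of every positive order, and $|X'|$ is comparable to $|X-TY|$.

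\begin{Lem}\label{L:Local}
There are constants $m_0$ and $A_0$ such that, for every integer $j\geq0$,
\[
    |I_T(h,b)|\ll_jT^d\,(1+T\rho(h))^{m_0-j}\,\|h\|^{A_0+2j}\,\|b\|_{C^{m_0+j}},
\]
uniformly in $h\in H/Z$, in $b$, and in large $T$.
\end{Lem}

\begin{proof}
Consider first $j=0$. If $\rho(h)\geq\delta$, the bound follows from (\ref{E:Growth}). If $\rho(h)\leq\delta$, then each Schwartz seminorm of the function (\ref{E:Translate}) is at most a fixed power of $1+T|Y|$ times some $C^l$-norm of $b$. So the bound follows from Lemma \ref{L:Scaling}(1).

For general $j$ we may assume that $T\rho(h)\geq1$. We integrate by parts, using the invariance of $\Theta_{iT}$ under conjugation. For $Y\in\fg$ it gives
\[
    \Theta_{iT}(\delta_h*\partial_Yf)=0,\qquad\text{where }\partial_Yf=(\Ad(h^{-1})Y)*f-f*Y.
\]
In exponential coordinates, $\partial_Y$ is a vector field with coefficient vector
\[
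    Y-\Ad(h^{-1})Y+\sum_kX_k\,u_{k,Y}(X).
\]
Here the $X_k$ are linear coordinates, and for $|Y|=1$ the $u_{k,Y}$ and all their derivatives are $O(\|h\|)$. Apply $\partial_Y$ to $f_{T,b}$. In the terms containing a factor $TX_k$, write $TX_ke^{-iT\langle\eta,X\rangle}=i\,\partial_{\eta_k}e^{-iT\langle\eta,X\rangle}$ and integrate by parts in $\eta$. We obtain
\begin{equation}\label{E:Parts}
    T\cdot I_T\left(h,\langle h\eta-\eta,Y\rangle\,b\right)=I_T(h,\mathcal L_Yb),
\end{equation}
where $\mathcal L_Y$ is a first order differential operator in $(X,\eta)$, independent of $T$, whose coefficients and their derivatives are $O(\|h\|)$.

Let $(Y_k)$ be an orthonormal basis of $\fg$, and put
\[
    c_k(\eta)=\frac{\langle h\eta-\eta,Y_k\rangle}{|h\eta-\eta|^2}.
\]
Since $\sum_k\langle h\eta-\eta,Y_k\rangle c_k=1$, formula (\ref{E:Parts}) gives
\[
    I_T(h,b)=T^{-1}I_T(h,b^\sharp),\qquad b^\sharp=\sum_k\mathcal L_{Y_k}(c_kb).
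\]
The linear map $\eta\mapsto h\eta-\eta$ has norm $O(\rho(h)\|h\|)$, and $|h\eta-\eta|\gg\rho(h)$ on $\Omega$ by Lemma \ref{L:Proper}. Hence $|\partial_\eta^\beta c_k|\ll\rho(h)^{-1}\|h\|^{|\beta|}$ on $\Omega$. In terms of the weighted norms
\[
    \|b\|_{l,h}=\max_{|\alpha|+|\beta|\leq l}\|h\|^{-|\beta|}\sup|\partial_X^\alpha\partial_\eta^\beta b|,
\]
it follows that
\[
    \|b^\sharp\|_{l,h}\ll_l\rho(h)^{-1}\|h\|^2\,\|b\|_{l+1,h}.
\]
We also have $\|b\|_{l,h}\leq\|b\|_{C^l}\leq\|h\|^l\|b\|_{l,h}$. Iterate $j$ times and then apply the case $j=0$. The comparison of the two norms costs a factor $\|h\|^{m_0}$, which we absorb in $A_0$.
\end{proof}

\subsection{Asymptotics of the relative character}

Recall that $D$ has degree $e$ and that $\sigma_D$ has no zero on $\Omega$.

\begin{Prop}\label{P:Asymptotic}
Let $T\to\infty$ along a sequence, and let $b_T$ be amplitudes converging to $b_\infty$ in the $C^\infty$ topology, with $b_\infty(0,\cdot)$ supported in $\Omega^\circ$. For a suitable normalization of $dh$,
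\[
    \lim T^{r-d-e}\int_{H/Z}\Theta_{iT}(\delta_h*D*f_{T,b_T})\,dh=\mu^0\left(\sigma_D\cdot b_\infty(0,\cdot)\right).
\]
\end{Prop}

\begin{proof}
By (\ref{E:Symbol}), the integrand equals $T^eI_T(h,b_T')$, where the amplitudes $b'_T$ converge to some $b'_\infty$ with $b'_\infty(0,\eta)=\sigma_D(\eta)b_\infty(0,\eta)$. We split $H/Z$ into three regions.

\smallskip
$\bullet$ \textit{Region 1}: $\|h\|>T^{1/4}$. By Proposition \ref{P:Decay}(2), the integrand is $O(\|h\|^{A-cL}T^{n_G+m+e})$. Since $\|h\|^{-A}$ is integrable, this region contributes
\[
    O\left(T^{e+n_G+m-(cL-2A)/4}\right).
\]
By (\ref{E:L}) and $d\geq0$, this is $o(T^{d+e-r})$.

\smallskip
$\bullet$ \textit{Region 2}: $\|h\|\leq T^{1/4}$ and $\rho(h)>\delta$. By Lemma \ref{L:Local}, the integrand is
\[
    O_j\left(T^{d+e+m_0+A_0/4-j/2}\right)
\]
for every $j$. The volume of the region is $O(T^{A/4})$, so its contribution is smaller than any power of $T$.

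\smallskip
$\bullet$ \textit{Region 3}: $\rho(h)\leq\delta$. Substitute $h=e^{Y/T}$ with $Y\in\fh'$. Then $dh=T^{-r}J(Y/T)\,dY$, where $J$ is smooth and $J(0)=1$. By Lemma \ref{L:Local}, the functions $T^{-d}I_T(e^{Y/T},b'_T)$ are $O((1+|Y|)^{-r-1})$ on this region, uniformly in $T$. For fixed $Y$, the function (\ref{E:Translate}) attached to $e^{Y/T}$ and $b_T'$ converges in the Schwartz space to
\[
    X\longmapsto\int b'_\infty(0,\eta)e^{-i\langle\eta,X-Y\rangle}d\eta,
\]
whose Fourier transform is $b_\infty'(0,\eta)e^{i\langle\eta,Y\rangle}$. By Lemma \ref{L:Scaling}(2) and dominated convergence, $T^{r-d-e}$ times the contribution of this region tends to
\[
    \int_{\fh'}\int b'_\infty(0,\eta)e^{i\langle\eta,Y\rangle}d\mu(\eta)\,dY=\mu^0\left(b'_\infty(0,\cdot)\right).\qedhere
\]
\end{proof}

\subsection{Non-vanishing and infinite multiplicity}

We shall use the following consequence of Lemma \ref{L:Fiber}(2). Let $\Phi$ be a polynomial that is non-zero at some $\xi'\in\Sigma_\nu(\tau)\cap\fh^\perp\cap\Omega^\circ$. Then there is an amplitude $b$, with $b(0,\cdot)$ supported in $\Omega^\circ$, such that
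\begin{equation}\label{E:Nonzero}
    \mu^0\left(\Phi\cdot b(0,\cdot)\right)\neq0.
\end{equation}
Indeed, take $b\geq0$ with $b(0,\xi')>0$, and with support so small that $\Phi/\Phi(\xi')$ has positive real part on the support of $b(0,\cdot)$.

\smallskip
$\bullet$ \textit{Step 1}: the proof of part (1). Suppose that $\Hom_H(\pi,\C)=0$. By Lemma \ref{L:Semicont}, all the functionals $\ell_{z,w}$ vanish. By (\ref{E:RelChar}) with $E=1$, the integral in Proposition \ref{P:Asymptotic} is then zero for every $T$ and every amplitude. This contradicts (\ref{E:Nonzero}) for $\Phi=\sigma_D$ and $\xi'=\xi$.

\smallskip
$\bullet$ \textit{Step 2}: the choice of an invariant. Assume the hypothesis of part (2). By Lemma \ref{L:Fiber}(1), the set $\mathcal Y=\calO\cap\fh^\perp\cap\Omega^\circ$ is a non-empty manifold of dimension $\dim\calO-r>r$. The fiber of the quotient map through a stable point is one complex orbit, whose real points have dimension $r$. So $\mathcal Y$ meets infinitely many fibers. Since $\calS^H$ has finitely many homogeneous generators, one of them takes infinitely many values on $\mathcal Y$. Choose $D_0\in\calU^H$ with this generator as symbol, and let $e_0$ be its degree.

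\smallskip
$\bullet$ \textit{Step 3}: the proof of part (2). Suppose that $\Hom_H(\pi,\C)$ has finite dimension $q$. By Lemma \ref{L:Semicont}, for every real $T$ the span of the functionals
\[
    \ell_{iT,w}\circ\pi_{iT}(D_0)^j,\qquad w\in V^\vee,\ j\geq0,
\]
has dimension at most $q$. This span is preserved by composition with $\pi_{iT}(D_0)$. Hence, for $T>0$, there is a non-zero polynomial $Q_T$ of degree at most $q$ such that $E_T=Q_T(T^{-e_0}D_0)$ satisfies
\[
    \ell_{iT,w}\circ\pi_{iT}(E_T)=0\qquad\text{for all }w\in V^\vee.
\]
Normalize the coefficient vector of $Q_T$ to have length one. Along a sequence $T\to\infty$, the polynomials $Q_T$ then converge to a non-zero polynomial $Q$.

Let $b$ be an amplitude with $b(0,\cdot)$ supported in $\Omega^\circ$. By (\ref{E:Symbol}), we have $E_T*f_{T,b}=f_{T,b_T}$, where $b_T$ converges along our sequence to an amplitude $b_\infty$ with
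\[
    b_\infty(0,\eta)=Q(\sigma_{D_0}(\eta))\,b(0,\eta).
\]
By (\ref{E:RelChar}) with $E=E_T$, the integrals in Proposition \ref{P:Asymptotic} vanish for these $b_T$. Therefore
\[
    \mu^0\left(\sigma_D\cdot Q(\sigma_{D_0})\cdot b(0,\cdot)\right)=0
\]
for all such $b$. But $\sigma_{D_0}$ takes infinitely many values on $\mathcal Y$, so $\Phi=\sigma_D\cdot Q(\sigma_{D_0})$ is non-zero at some point of $\mathcal Y$. This contradicts (\ref{E:Nonzero}), and Theorem \ref{T:Main} is proved.

\end{document}
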